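\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsfonts}

\def\RR{\mathbb R}
\def\CC{\mathbb C}
\def\CP{\mathbb{CP}}
\def\EH{\mathfrak S}
\def\Yam{\mathcal Y}
\def\Lin{\mathcal L}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\DeclareMathOperator{\dv}{div}

\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newenvironment{proof}{\medskip\noindent{\bf Proof.}}{\hfill\rule{.5em}{1em}\medskip}

\begin{document}
\sloppy

\title{Einstein-Maxwell Metrics, Yamabe Minimizers, and Ruled Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
LeBrun showed that a K\"ahler class on $\CP_1\times\CP_1$ can give rise to two different
solutions of the Einstein-Maxwell equations, and asked which of his new solutions are Yamabe
metrics. We show that a strongly Hermitian solution on this surface is Yamabe exactly when it is
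the only one arising from its K\"ahler class. Thus a product of round spheres is Yamabe whenever
the areas differ by a factor of at most $2$, while the non-K\"ahler solutions are never Yamabe.
We also prove that $S^2\times S^2$ has Yamabe invariant at least $32\pi/\sqrt3$, which exceeds
the conjectured lower bound $12\pi\sqrt2$.
\end{abstract}

A Riemannian metric $h$ and a $2$-form $F$ on an oriented $4$-manifold $M$ solve the
{\em Einstein-Maxwell equations} if
$$dF=0,\qquad d\star F=0,\qquad [r+F\circ F]_0=0,$$
where $r$ is the Ricci tensor and $[~]_0$ denotes the trace-free part. On a complex surface
$(M,J)$, a solution is called {\em strongly Hermitian} if $h$ and $F$ are $J$-invariant.
LeBrun \cite{leb} proved that, for compact $M$, the metrics which occur are the metrics
$h=f^{-2}g$ of constant scalar curvature with $g$ K\"ahler and $f>0$ a holomorphy potential.
We then say that $h$ {\em arises from} the K\"ahler class of $g$. His Theorem C shows that
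uniqueness fails for this problem: suitable K\"ahler classes on $\CP_1\times\CP_1$ give rise both
to a product of round spheres and to a non-K\"ahler solution. Apostolov and Maschler \cite{am}
and Lahdili \cite{lah} later proved that there are no other strongly Hermitian solutions on
this surface.

Having constant scalar curvature $s_h$, each of these metrics is a critical point of
$$\EH(h)=\frac{\int_M s_h\,d\mu_h}{\sqrt{\int_M d\mu_h}}$$
on its conformal class. The infimum of $\EH$ on a conformal class is the {\em Yamabe constant}
of the class, and a metric attaining it is a {\em Yamabe metric}. LeBrun \cite[\S4]{leb} asked
which of his non-K\"ahler solutions are Yamabe. For the products, the Einstein case is settled by
Obata's theorem \cite{obata}, and nearby cases by a perturbation argument of B\"ohm, Wang and
Ziller \cite{bwz}. The question for both families is recorded as open in \cite{lst}; see also
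\cite{lebsigma}, and \cite{amt} for some non-minimizing solutions on another surface. Our first
result answers it completely, and so sharpens LeBrun's Theorem C to a dichotomy.

\begin{main}\label{dichotomy}
Let $\Omega$ be a K\"ahler class on $\CP_1\times\CP_1$, and let $\rho\geq1$ be the ratio of the
areas it assigns to the two factors. Count solutions up to isometry and rescaling.
\begin{itemize}
\item[{\rm(i)}] If $\rho\leq2$, exactly one strongly Hermitian Einstein-Maxwell metric arises
from $\Omega$, namely the product of round spheres. It is a Yamabe metric, and up to scale it is
the only Yamabe metric in its conformal class.
\item[{\rm(ii)}] If $\rho>2$, exactly two such metrics arise from $\Omega$. Neither is even a local
minimum of $\EH$ on its conformal class.
\end{itemize}
\end{main}

The count of solutions comes from \cite{leb,am,lah}, and the instability of the product for
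$\rho>2$ is elementary and well known. What is new is the minimality in (i), on the whole optimal
range, and the instability of every non-K\"ahler solution. These are proved in
\S\ref{products} and \S\ref{saddles}.

LeBrun's question was motivated by the {\em Yamabe invariant} $\Yam(M)$, the supremum of the
Yamabe constants of all conformal classes on $M$. He conjectured that
$$\Yam(S^2\times S^2)\geq\Yam(\CP_2)=12\pi\sqrt2\approx53.31,$$
and observed that this would follow if one of his non-K\"ahler metrics were Yamabe. As far as we
know, the best bound to date is $\Yam(S^2\times S^2)>16\pi\approx50.27$, from \cite{bwz}.
Although Theorem \ref{dichotomy} closes the proposed route, its case $\rho=2$ proves the
conjecture, since that product has $\EH=12\pi\sqrt2$. In \S\ref{ruled} we go further, by an
independent argument.

\begin{main}\label{bound}
Let $M$ be a holomorphic $\CP_1$-bundle over a compact Riemann surface of any genus; for example,
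$M=\CP_1\times\CP_1$ or $\CP_2\#\overline{\CP}_2$. Then
$$\Yam(M)\geq\frac{32\pi}{\sqrt3}=\frac{2\sqrt2}{3}\,\Yam(S^4)\approx58.04 .$$
Consequently, every rational or ruled surface has Yamabe invariant at least $\Yam(\CP_2)$.
\end{main}

The main step is to prove the same lower bound, about $0.94\,\Yam(S^4)$, for the Yamabe constant
of $\RR^2\times S^2$. Petean and Ruiz \cite{pr} obtained about $0.68\,\Yam(S^4)$ by isoperimetric
comparison, a method later refined in \cite{rv}. The possibility that this constant exceeds
$12\pi\sqrt2$ was raised by Akutagawa and Botvinnik \cite{ab}. Our bound is within $2.3\%$ of the
upper bound found by Akutagawa, Florit and Petean \cite{afp}, but we do not determine the exact
value; see \S\ref{conclusion}.

\section{Preliminaries}\label{prelim}

We use the convention $\Delta=\dv\nabla$. The unit sphere in $\CC\times\RR$ is denoted by
$(S,g_S)$, and $\av{\cdot}$ denotes the average over $S$ or $S\times S$.

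On a compact $4$-manifold,
\begin{equation}\label{quotient}
\EH(\varphi^2g)=\frac{\int(6|\nabla\varphi|^2+s_g\varphi^2)\,d\mu_g}
{\left(\int\varphi^4\,d\mu_g\right)^{1/2}} .
\end{equation}
This quotient attains its infimum on $H^1-\{0\}$, and every non-negative minimizer is smooth and
positive \cite{lp}. A critical point $\varphi>0$ satisfies
$-\Delta\varphi+\frac16s_g\varphi=c\varphi^3$ for a constant $c$. If $\int\varphi^3\psi\,d\mu_g=0$,
the second variation in the direction $\psi$ is a positive multiple of
\begin{equation}\label{second}
\mathcal H(\psi)=\int\psi\,\Lin\psi\;d\mu_g,\qquad \Lin=-\Delta+\tfrac16s_g-3c\varphi^2 .
\end{equation}

We will use three sharp inequalities. The first is Lieb's Hardy-Littlewood-Sobolev inequality
\cite{lieb}: the average of $k(p)k(p')/|p-p'|$ over $S\times S$ is at most
$\av{|k|^{4/3}}^{3/2}$. Since $|p-p'|^{-1}=\sum_lP_l(p\cdot p')$, where the $P_l$ are the Legendre
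polynomials, for a function $k$ of the height $x\in[-1,1]$ this reads
\begin{equation}\label{hls}
\sum_{l\geq0}\av{kP_l(x)}^2\leq\av{|k|^{4/3}}^{3/2}.
\end{equation}
The second is Onofri's inequality \cite{onofri}: for smooth $v$ on $S$,
\begin{equation}\label{onofri}
\log\av{e^v}\leq\av v+\tfrac14\av{|\nabla v|^2}.
\end{equation}
The third is due to Del Pino and Dolbeault \cite{dpd}: for $\psi\in H^1(\RR^2)$,
\begin{equation}\label{gn}
\left(\int\psi^4\right)^2\leq\frac2{3\pi}\left(\int|\psi|^3\right)^2\int|\nabla\psi|^2,
\end{equation}
with equality for $\psi=(1+|x|^2)^{-1}$.

We will also rearrange functions on $S$ into increasing functions of the height. This operation
preserves distribution functions and order, is a contraction in $L^2$, and does not increase the
Dirichlet integral \cite{baernstein}.

Finally, we put the non-K\"ahler solutions of \cite[\S3]{leb} in a convenient form. They depend on
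parameters $0<a<b$, and after rescaling we may assume $a+b=1$. For $t\in[a,b]$, set
$$p=ab\in(0,\tfrac14),\qquad\kappa=p(b-a),\qquad\sigma=t(1-t),\qquad\Theta=\sigma^2-p^2 .$$
LeBrun's quartic is then $\Theta/\kappa$, and up to scale his metrics are
\begin{equation}\label{lebrun}
h=t^{-2}g,\qquad g=\frac{dt^2}{\Theta}+\frac{\Theta}{\kappa^2}\,d\theta^2+g_S,
\qquad\theta\in\RR/2\pi\mathbb Z .
\end{equation}
The two factors of $g$ have areas $2\pi/p$ and $4\pi$. Hence $\rho=1/(2p)$, and each $\rho>2$
occurs exactly once. (The January 2015 version of \cite{leb} states this only for $\rho>4$.)

By \cite[Corollary 1]{lah}, which builds on \cite{am}, every strongly Hermitian Einstein-Maxwell
metric on $\CP_1\times\CP_1$ is homothetic either to a product of round spheres or to one of the
metrics \eqref{lebrun}. In both families $\rho$ is a homothety invariant, because it can be read
off from the periods of a self-dual or anti-self-dual harmonic form on the primitive homology
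classes of square zero. This gives the count of solutions in Theorem \ref{dichotomy}.

\section{The Product Solutions}\label{products}

Subscripts $1$ and $2$ will refer to the factors of $S\times S$, and $(z_1,x)$, $(z_2,y)$ will be
the coordinates on them. Our goal is the following sharp Sobolev inequality.

\begin{thm}\label{sobolev}
Every smooth positive function $\varphi$ on $S\times S$ satisfies
\begin{equation}\label{sharp}
\av{\varphi^4}^{1/2}\leq Q(\varphi):=\av{\varphi^2+|\nabla_1\varphi|^2+2|\nabla_2\varphi|^2},
\end{equation}
with equality only if $\varphi$ is constant.
\end{thm}

On a single sphere, Beckner \cite{beckner} deduced sharp Sobolev inequalities from Lieb's
inequality by comparing eigenvalues. The eigenvalues of $Q$ are
$$\lambda_{lm}=1+l(l+1)+2m(m+1),$$
and the same approach would require the numbers
$$b_{lm}=\frac{(2l+1)(2m+1)}{\lambda_{lm}}$$
to be at most $1$. This is false, as $b_{11}=9/7$. We will show that it holds on average over
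every rectangle with a corner at the origin, and that a minimizer sees only such averages.

\begin{lem}\label{boxes}
For all positive integers $j$ and $k$,
$$\sum_{0\leq l<j}\ \sum_{0\leq m<k}b_{lm}\leq jk,$$
with equality only if $(j,k)=(1,1)$ or $(2,1)$.
\end{lem}
\begin{proof}
We have $b_{00}=b_{10}=1$, while $b_{l0}<1$ for $l\geq2$ and $b_{0m}<1$ for $m\geq1$. Also
$b_{01}+b_{11}=66/35<2$, and $b_{0m}+b_{1m}\leq4b_{0m}\leq20/13<2$ for $m\geq2$. This settles the
cases $k=1$ and $j\leq2$, so assume that $j\geq3$ and $k\geq2$.

We compare $b_{lm}$ with
$$I_{lm}=\int_{l^2}^{(l+1)^2}\!\!\int_{m^2}^{(m+1)^2}\frac{d\eta\,d\xi}{\xi+2\eta}.$$
The function
$$K(A,B)=\int_0^A\!\!\int_0^B\frac{d\eta\,d\xi}{\xi+\eta}
=\int_0^\infty(1-e^{-A\tau})(1-e^{-B\tau})\frac{d\tau}{\tau^2}$$
equals $(A+B)\log(A+B)-A\log A-B\log B$. By the Cauchy-Schwarz inequality,
$K(A,B)\leq\sqrt{K(A,A)K(B,B)}=2\sqrt{AB}\,\log2$. Therefore
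\begin{equation}\label{entropy}
\sum_{l<j}\sum_{m<k}I_{lm}=\tfrac12K(j^2,2k^2)\leq(\sqrt2\log2)\,jk<0.9803\,jk .
\end{equation}

Now fix $(l,m)$, and write $\alpha=2l+1$, $\beta=2m+1$, $\lambda=\lambda_{lm}$ and
$X=\lambda+\frac12$, so that $\alpha^2+2\beta^2=4X-3$. The rectangle defining $I_{lm}$ has area
$\alpha\beta$. On it, $\xi+2\eta$ is symmetrically distributed about $X$, with variance
$(\alpha^2+4\beta^2)/12\geq(4X-1)/12$. Since
$$\frac12\left(\frac1{X+\tau}+\frac1{X-\tau}\right)\geq\frac1X+\frac{\tau^2}{X^3}
\qquad\mbox{for }|\tau|<X,$$
we obtain
$$b_{lm}-I_{lm}\leq\alpha\beta\left(\frac1\lambda-\frac1X-\frac{4X-1}{12X^3}\right)
=\alpha\beta\,\frac{2X^2+3X-\frac12}{12\lambda X^3}.$$
As $\alpha\beta\leq(4X-3)/(2\sqrt2)$, it follows that
$$b_{lm}-I_{lm}\leq\frac{(4X-3)(2X+3)}{24\sqrt2\,\lambda X^2}\leq\frac{8+6/X}{24\sqrt2\,\lambda}.$$
If $l\geq3$ or $m\geq2$, then $\lambda\geq13$, and the last expression is less than $0.0192$.
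The six remaining terms contribute
$$\sum_{l<3}\sum_{m<2}(b_{lm}-I_{lm})=\frac{328}{55}-\frac{17\log17-9\log9-8\log8}{2}
=0.086\ldots<0.09 .$$
Together with \eqref{entropy}, this bounds our sum by $0.9803\,jk+0.09+0.0192\,(jk-6)<jk$.
\end{proof}

The quotient $Q(\varphi)/\av{\varphi^4}^{1/2}$ is a constant multiple of \eqref{quotient} for the
metric $g_S+\frac12g_S$, so it has a minimizer. Rearranging in one factor does not increase $Q$:
for derivatives along the other factor, apply the $L^2$-contraction property to difference
quotients along rotations. Rearrange first in one factor and then in the other. Since
rearrangement preserves order, the result is a minimizer which depends only on $(x,y)$ and is
non-decreasing in each variable. It is smooth and positive on $S\times S$, and hence, by its
rotational symmetry, is a smooth function on $[-1,1]^2$. After scaling, it satisfies
\begin{equation}\label{euler}
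(-\Delta_1-2\Delta_2+1)\varphi=\varphi^3 .
\end{equation}

\begin{lem}\label{absolute}
For this minimizer, $\varphi_{ij}:=\partial_x^i\partial_y^j\varphi\geq0$ for all $i,j\geq0$.
\end{lem}
\begin{proof}
We use induction on $i+j$, the cases $i+j\leq1$ being known. Let $i+j\geq2$, and set
$Z=z_1^iz_2^j$. The operator $u\mapsto Z\,\partial_x^i\partial_y^ju$, applied to functions of
$(x,y)$, commutes with $\Delta_1$ and $\Delta_2$; this is the usual passage from Legendre
polynomials to associated Legendre functions. Applying it to \eqref{euler} gives
$$\Lin(Z\varphi_{ij})=ZR,\qquad R=\partial_x^i\partial_y^j(\varphi^3)-3\varphi^2\varphi_{ij},$$
where $\Lin=-\Delta_1-2\Delta_2+1-3\varphi^2$. By the Leibniz rule and the inductive hypothesis,
$R\geq0$.

Regard $\mathcal H$ as a Hermitian form on complex-valued $H^1$ functions, computed with averages.
Let $u=\max(-\varphi_{ij},0)$. Pairing the last equation with $Zu$ yields
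$$\mathcal H(Zu)=-\av{|Z|^2uR}\leq0 .$$
On the other hand, with $v=|Z|u$,
$$\mathcal H(Zu)=\mathcal H(v)+\av{\left(\frac{i^2}{1-x^2}+\frac{2j^2}{1-y^2}\right)v^2}.$$
Set $\psi=vz_1/|z_1|$ if $i\geq1$, and $\psi=vz_2/|z_2|$ otherwise. Then $\psi$ is Lipschitz, and
$\mathcal H(\psi)$ is given by the same formula with the coefficients $(i^2,2j^2)$ replaced by
$(1,0)$ or $(0,2)$. Because $i+j\geq2$, we get $\mathcal H(Zu)\geq\mathcal H(\psi)+\av{v^2}$. But
$\psi$ is orthogonal to $\varphi^3$, so $\mathcal H(\psi)\geq0$ by minimality. Hence $v=0$.
\end{proof}

\medskip\noindent{\bf Proof of Theorem \ref{sobolev}.}
Let $\varphi$ be the rearranged minimizer, and put $N=\av{\varphi^4}$. By \eqref{euler} the minimum
of our quotient is $\sqrt N$, so comparison with constants gives $N\leq1$. Let $f=\varphi^3$, and
define
$$\hat f_{lm}=\av{fP_l(x)P_m(y)},\qquad
c_{lm}=\hat f_{lm}-\hat f_{l+1,m}-\hat f_{l,m+1}+\hat f_{l+1,m+1}.$$
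These sequences decay rapidly. Rodrigues' formula for Jacobi polynomials gives
$$P_l-P_{l+1}=\frac{(-1)^l}{2^l\,l!}\frac{d^l}{dx^l}\left[(1-x)^{l+1}(1+x)^l\right].$$
Integrating by parts, we see that $c_{lm}$ is the integral of $\partial_x^l\partial_y^mf$ against a
non-negative weight. Thus $c_{lm}\geq0$ by Lemma \ref{absolute}. Since
$\hat f_{lm}=\sum_{l'\geq l,\,m'\geq m}c_{l'm'}$, the array $\hat f$ is a non-negative combination
of indicator functions of rectangles $\{l<j,\ m<k\}$. The intersection of two such rectangles is
another one, so the same is true of $\hat f^2$. Moreover, the rectangle with $(j,k)=(l+1,m+1)$
occurs in $\hat f^2$ with weight at least $c_{lm}^2$. Equation \eqref{euler}, Parseval's identity
and Lemma \ref{boxes} now give
\begin{equation}\label{chain}
N=\av{f\varphi}=\sum_{l,m}b_{lm}\hat f_{lm}^2\leq\sum_{l,m}\hat f_{lm}^2 .
\end{equation}

We estimate the right-hand side one factor at a time, by a standard mixed-norm argument;
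cf.\ \cite{adh}. Let $k_l(y)=\av{fP_l(x)}_1$ be the average over the first factor. Using
\eqref{hls} in $y$, the reverse Minkowski inequality in $L^{2/3}$, and \eqref{hls} in $x$, we find
$$\sum_{l,m}\hat f_{lm}^2\leq\sum_l\av{(k_l^2)^{2/3}}^{3/2}
\leq\Big\langle\Big(\sum_lk_l^2\Big)^{2/3}\Big\rangle^{3/2}\leq\av{f^{4/3}}^{3/2}=N^{3/2}.$$
Hence $N=1$, which proves \eqref{sharp}.

Equality must then hold in \eqref{chain}. By Lemma \ref{boxes}, only $c_{00}$ and $c_{10}$ can be
non-zero, so $f$ is an affine function of $x$. By \eqref{euler}, so is $\varphi$. As
$f=\varphi^3$, both are constant. Finally, every non-negative minimizer has the same distribution
function as its rearrangement, and so is constant too.
\hfill\rule{.5em}{1em}\medskip

Now consider $g=\rho\,g_S+g_S$, whose scalar curvature is $2(1+\rho)/\rho$. By \eqref{quotient},
$$\frac{\EH(\varphi^2g)}{\EH(g)}=\av{\varphi^4}^{-1/2}
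\av{\varphi^2+\frac3{1+\rho}|\nabla_1\varphi|^2+\frac{3\rho}{1+\rho}|\nabla_2\varphi|^2}.$$
If $1\leq\rho\leq2$, the pair of gradient coefficients is a convex combination of $(1,2)$ and
$(2,1)$. Theorem \ref{sobolev}, used in both orders of the factors, shows that the ratio is at
least $1$, with equality only for constant $\varphi$. This proves Theorem \ref{dichotomy}(i).
If $\rho>2$, then at $\varphi=1$ we have
$$\Lin x=\left(\frac2\rho-\frac{s_g}3\right)x=\frac{2(2-\rho)}{3\rho}\,x ,$$
so $\mathcal H(x)<0$ and the product is not a local minimum.

\section{The Non-K\"ahler Solutions}\label{saddles}

The metrics \eqref{lebrun} branch off from the products exactly where the latter become unstable,
so one might expect them to inherit the minimizing property. However, $\EH$ can always be lowered
by breaking their axial symmetry.

\begin{prop}\label{unstable}
For each metric $h$ in \eqref{lebrun}, the second variation of $\EH$ is negative in some conformal
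direction.
\end{prop}
\begin{proof}
Primes denote $t$-derivatives. We have $(\sigma')^2=1-4\sigma$ and $\kappa^2=p^2(1-4p)$, whence
$$\Theta''=2-12\sigma,\qquad s_g=2-\Theta''=12\sigma,\qquad
\frac{\kappa^2-\frac14(\Theta')^2}{\Theta}=4\sigma-1+\frac{4p^2}{\sigma+p}.$$
The function $\varphi=1/t$ satisfies $-(\Theta\varphi')'+2\sigma\varphi=2p^2\varphi^3$, so the
operator in \eqref{second} is $\Lin=-\Delta_g+2\sigma-6p^2/t^2$.

The function $\sqrt\Theta\cos\theta$ is smooth on the first factor. For any smooth $\chi(t)$,
$$\frac{\Lin(\chi\sqrt\Theta\cos\theta)}{\sqrt\Theta\cos\theta}
=-\Theta\chi''-2\Theta'\chi'
+\left(-\frac{\Theta''}2+\frac{\kappa^2-\frac14(\Theta')^2}{\Theta}+2\sigma-\frac{6p^2}{t^2}\right)\chi .$$
Take $\chi=t^{-2}$ and $\psi=t^{-2}\sqrt\Theta\cos\theta$. Then
\begin{eqnarray*}
\Lin\psi&=&\left[-6(1-t)^2+8(1-t)(1-2t)+12\sigma-2+\frac{4p^2}{\sigma+p}\right]\psi\\
&=&2\left[\frac{2p^2}{\sigma+p}-t^2\right]\psi .
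\end{eqnarray*}
The area form of the first factor is $\kappa^{-1}dt\wedge d\theta$, so $\mathcal H(\psi)$ is a
constant multiple of
$$\int_a^b\frac{(\sigma-p)\left[2p^2-t^2(\sigma+p)\right]}{t^4}\,dt
=\left[\frac{(\sigma-p)^2(\sigma+2p)}{3t^3}\right]_a^b=0 .$$
Here we used $t\sigma'=\sigma-t^2$ and $\sigma(a)=\sigma(b)=p$.

Thus $\mathcal H(\psi)=0$. But $\Lin\psi\not\equiv0$, because $2p^2/(\sigma+p)-t^2$ equals
$a(b-a)\neq0$ at $t=a$. Hence, for small $\varepsilon>0$,
$$\mathcal H(\psi-\varepsilon\Lin\psi)=-2\varepsilon\int(\Lin\psi)^2d\mu_g+O(\varepsilon^2)<0 .$$
The function $\psi-\varepsilon\Lin\psi$ is $\cos\theta$ times a function of $t$, and so is
orthogonal to $\varphi^3$, as required.
\end{proof}

This completes the proof of Theorem \ref{dichotomy}.

\section{Ruled Surfaces}\label{ruled}

To prove Theorem \ref{bound}, we will estimate the quotient \eqref{quotient} on $\RR^2\times S$ in
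terms of the third and fourth moments of $\varphi$ on the spheres. This takes one inequality on
the fiber and one on the base. The first is a spherical counterpart of \eqref{gn}. Its proof
combines Onofri's inequality with integral identities in the style of Obata \cite{obata} and
Bidaut-V\'eron and V\'eron \cite{bvv}.

\begin{prop}\label{fiber}
Every non-negative $\varphi\in H^1(S)$ satisfies
$$\av{\varphi^4}^2\leq\av{\varphi^3}^2\av{3|\nabla\varphi|^2+\varphi^2}.$$
\end{prop}
\begin{proof}
Write $A=\av{|\varphi|^3}$, $N=\av{\varphi^4}$ and $E=\av{|\nabla\varphi|^2+\frac13\varphi^2}$.
Suppose that the supremum $\Lambda\leq\infty$ of $N^2/(A^2E)$ is greater than $3$, the value at
the constants.

We first show that $\Lambda$ is attained. Take a non-negative maximizing sequence $\varphi_k$,
rearranged to be non-increasing in the colatitude $\theta$, and normalized so that $E=1$. We may
assume that it converges weakly in $H^1$ and strongly in $L^4$. If the limit is non-zero, it is a
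maximizer. Suppose instead that the limit is zero. Given $\eta>0$, choose a cap
$\{\theta\leq\theta_0\}$ on which the area distortion of stereographic projection varies by a
factor of at most $1+\eta$. By monotonicity, $\varepsilon_k=\varphi_k(\theta_0)\to0$, and
$\psi_k=(\varphi_k-\varepsilon_k)_+$ is supported in the cap. Considering separately the points
where $\varphi_k$ does and does not exceed $(1+\eta^{-1})\varepsilon_k$, we see that
$$\varphi_k^4\leq(1+\eta)^4\psi_k^4+(1+\eta^{-1})\,\varepsilon_k\varphi_k^3 .$$
The Dirichlet integral of $\psi_k$ is conformally invariant, and is at most $4\pi$. Hence
\eqref{gn} gives $N(\psi_k)\leq(1+\eta)\sqrt{8/3}\,A(\psi_k)$. Since $A(\psi_k)\leq A(\varphi_k)$,
we get $\sqrt\Lambda\leq(1+\eta)^5\sqrt{8/3}$, which is impossible for small $\eta$.

So there is a maximizer $\varphi=\varphi(\theta)\geq0$. It solves
\begin{equation}\label{el}
-\Delta\varphi+\tfrac13\varphi+\alpha\varphi^2=\beta\varphi^3,\qquad\alpha=3E/A,\quad\beta=4E/N,
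\end{equation}
and is therefore smooth and positive. We will reach a contradiction by showing that it is
constant. Let $u=1/\varphi$ and $C=\cot\theta$, let primes denote $\theta$-derivatives, and set
$$\zeta=\frac{u'}u,\qquad\delta=\frac{u''+Cu'}u,\qquad q=\frac{u''-Cu'}u,\qquad
v=\alpha\varphi,\qquad w=v-\delta-1 .$$
The last four are smooth functions on $S$, and $\zeta\partial_\theta=\nabla\log u$. Equation
\eqref{el} becomes
\begin{equation}\label{el2}
\beta\varphi^2=\delta-2\zeta^2+v+\tfrac13=2v-w-\tfrac23-2\zeta^2 .
\end{equation}
We have $v'=-\zeta v$ and $\zeta'=\frac12(\delta+q)-\zeta^2=q+C\zeta-\zeta^2$. Differentiating
\eqref{el2} and eliminating $\beta\varphi^2$ gives $\delta'=\zeta(2q-v-\frac23)$. Since
$q=\delta-2C\zeta$, it follows that
$$w'=\zeta\left(\tfrac23-2q\right),\qquad q'=\zeta\left(q+\tfrac13-w\right)-2Cq .$$
For any function $G(\theta)$, we have $\dv(G\zeta\partial_\theta)=G(\delta-\zeta^2)+G'\zeta$.
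Therefore
\begin{eqnarray}
\dv\left(q\zeta\partial_\theta\right)&=&q^2+\zeta^2\left(\tfrac13-w\right),\label{div1}\\
\dv\left(v(w-2q)\zeta\partial_\theta\right)&=&v\left(w\delta-2q^2\right).\label{div2}
\end{eqnarray}
In addition, $\av{\varphi^2\delta}=\av{\varphi^3\Delta u}=3\av{|\nabla\varphi|^2}$, so the value of
$\alpha$ gives
\begin{equation}\label{orth}
\av{\varphi^2w}=\alpha A-3E=0 .
\end{equation}

Put $Z=\av{\zeta^2}$. Averaging \eqref{div1} shows that $\av{\zeta^2w}\geq Z/3$. Averaging
\eqref{div2}, and using $\delta=v-1-w$ and \eqref{orth}, shows that
$\av{vw}=-\av{v(w^2+2q^2)}\leq0$. If we multiply \eqref{el2} by $w$ and average, these facts and
\eqref{orth} yield
\begin{equation}\label{key}
\av{w^2}+\tfrac23Z\leq-\tfrac23\av w .
\end{equation}

To estimate $\av w$, let $\ell=\av{\log\varphi}$. Inequality \eqref{onofri} gives
$N\leq e^{4\ell+4Z}$, while Jensen's inequality gives $\av{\varphi^2}^2\geq e^{4\ell}$. With
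$c=\av{\varphi^2}/N$, equation \eqref{orth} therefore implies
$$\av w^2=\av{w(1-c\varphi^2)}^2\leq\av{w^2}\Big(1-\frac{\av{\varphi^2}^2}N\Big)
\leq\av{w^2}(1-e^{-4Z})\leq4Z\av{w^2}.$$
Inserting this in \eqref{key}, we obtain
$$\av{w^2}+\tfrac23Z\leq\tfrac43\sqrt{Z\av{w^2}}\leq\av{w^2}+\tfrac49Z .$$
Thus $Z=0$ and $\varphi$ is constant, contradicting $\Lambda>3$.
\end{proof}

For the base, we use the mass-transport method of Cordero-Erausquin, Nazaret and Villani
\cite{cnv}.

\begin{lem}\label{base}
Let $A$ and $N$ be non-negative, compactly supported $C^1$ functions on $\RR^2$ with the same zero
set. Then, with integrals taken over $\{N>0\}$,
$$16\pi\int N\leq\int\frac{|\nabla A|^2}N\cdot\int\frac{N^2}{A^2}.$$
\end{lem}
\begin{proof}
Call the two integrals on the right $X$ and $W$. We may assume that they are finite and, by
homogeneity, that $\int N=1$. Let $N_0$ be a compactly supported probability density. By the
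theorems of Brenier and McCann, as stated in \cite[\S2]{cnv}, there is a convex Lipschitz function
$\Phi$ on $\RR^2$ whose gradient pushes $N\,dx$ forward to $N_0\,dy$, and
$N=N_0(\nabla\Phi)\det D^2\Phi$ almost everywhere on $\{N>0\}$. Here $D^2\Phi\geq0$ is the
absolutely continuous part of the distributional Hessian. In particular, $2\sqrt{\det D^2\Phi}$ is
at most the distributional Laplacian of $\Phi$, so
$$2\int A\sqrt{\det D^2\Phi}\leq-\int\nabla A\cdot\nabla\Phi
\leq X^{1/2}\left(\int|y|^2N_0\,dy\right)^{1/2}.$$
On the other hand, by H\"older's inequality,
$$\int N_0^{2/3}dy=\int N^{2/3}(\det D^2\Phi)^{1/3}
\leq W^{1/3}\left(\int A\sqrt{\det D^2\Phi}\right)^{2/3}.$$
Hence $4\big(\int N_0^{2/3}\big)^3\leq XW\int|y|^2N_0$. By truncation, this also holds for
$N_0=\frac2\pi(1+|y|^2)^{-3}$. For this density, $\big(\int N_0^{2/3}\big)^3=4\pi$ and
$\int|y|^2N_0=1$.
\end{proof}

\begin{thm}\label{cylinder}
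Every smooth, compactly supported function $\varphi$ on $\RR^2\times S$ satisfies
$$\int\left(6|\nabla\varphi|^2+2\varphi^2\right)d\mu\geq\frac{32\pi}{\sqrt3}
\left(\int\varphi^4d\mu\right)^{1/2}.$$
\end{thm}
\begin{proof}
Let $A=\av{|\varphi|^3}$ and $N=\av{\varphi^4}$ be the averages over the spheres, regarded as
functions on $\RR^2$, and define $X$ and $W$ as above. The Cauchy-Schwarz inequality and
Proposition \ref{fiber} give
$$\av{|\nabla_{\RR^2}\varphi|^2}\geq\frac{|\nabla A|^2}{9N},\qquad
\av{|\nabla_S\varphi|^2+\tfrac13\varphi^2}\geq\frac{N^2}{3A^2}$$
wherever $N>0$. By Lemma \ref{base}, the left-hand side of our inequality is thus at least
$$24\pi\left(\frac X9+\frac W3\right)\geq48\pi\sqrt{\frac{XW}{27}}
\geq\frac{32\pi}{\sqrt3}\left(4\pi\int N\right)^{1/2}.$$
Since $4\pi\int N=\int\varphi^4d\mu$, the result follows.
\end{proof}

The passage to compact surfaces is the localization argument of \cite[Theorem 1.1]{afp}, which
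also works for twisted bundles.

\medskip\noindent{\bf Proof of Theorem \ref{bound}.}
Reduce the structure group of $M\to\Sigma$ to $SO(3)$, and choose a connection and a metric
$g_\Sigma$. Let $g_T$ be the resulting submersion metric with unit round fibers and base
$T^2g_\Sigma$. By O'Neill's formula, its scalar curvature tends uniformly to $2$ as $T\to\infty$.

Given $\eta>0$, cover $\Sigma$ by finitely many small coordinate disks, over which the bundle is
trivialized and on which $g_\Sigma$ is nearly Euclidean. The connection forms have norm $O(1/T)$
with respect to $T^2g_\Sigma$. Thus, if the disks are small enough and $T$ is large, $g_T$ is so
close in $C^0$ to the metric of $\RR^2\times S$ over each disk that Theorem \ref{cylinder} holds
for functions supported there, with the constant $Y_\eta=(1-\eta)32\pi/\sqrt3$. Choose smooth
functions $\chi_i$ on $\Sigma$, supported in the disks, with $\sum\chi_i^2=1$. For any smooth
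$\varphi$ on $M$,
$$Y_\eta\|\varphi\|_{L^4}^2\leq Y_\eta\sum_i\|\chi_i\varphi\|_{L^4}^2
\leq\int_M\Big[6|\nabla\varphi|^2+\Big(2+6\sum_i|\nabla\chi_i|^2\Big)\varphi^2\Big]d\mu_{g_T}.$$
Since $|\nabla\chi_i|=O(1/T)$, the right-hand side is at most $1+o(1)$ times the numerator of
\eqref{quotient}, uniformly in $\varphi$. Letting $T\to\infty$ and then $\eta\to0$ gives
$\Yam(M)\geq32\pi/\sqrt3$.

A rational or ruled surface is diffeomorphic either to $\CP_2$ or to a connected sum
$M\#k\overline{\CP}_2$, with $M$ as above. The last assertion therefore follows from the value
$\Yam(\CP_2)=12\pi\sqrt2$ \cite{lebcp2} and Kobayashi's inequality \cite{kob}, which says that
$\Yam(M_1\#M_2)\geq\min(\Yam(M_1),\Yam(M_2))$ when both invariants are positive.
\hfill\rule{.5em}{1em}

\section{Concluding Remarks}\label{conclusion}

Theorem \ref{dichotomy} is optimal, but we do not expect the same of Theorem \ref{bound}.
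Akutagawa, Florit and Petean \cite{afp} computed numerically that the best constant in Theorem
\ref{cylinder}, among functions of the $\RR^2$ variable alone, is $59.40\ldots$, and they asked
whether such functions realize the true infimum. We have not been able to prove this. The constant
in Proposition \ref{fiber} cannot be improved, since equality holds for constant functions, so
closing the gap by our method would require a fiber inequality of a different form.

For the Yamabe invariant itself, we now have
$$\frac{2\sqrt2}3\,\Yam(S^4)\leq\Yam(S^2\times S^2)\leq\Yam(S^4)=8\pi\sqrt6 .$$
The values of $\EH$ on the metrics \eqref{lebrun} tend to the upper bound as $\rho\to\infty$.
By Proposition \ref{unstable}, however, each of them is strictly larger than the Yamabe constant of
its conformal class. Whether $\Yam(S^2\times S^2)=\Yam(S^4)$ remains open.

\end{document}
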